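# A Wiener-type test for Hunt's hypothesis for Lévy operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hunt's hypothesis (H) says that irregular boundary points are negligible for the exterior Dirichlet problem in every domain. Getoor asked which Lévy processes satisfy it. We give an explicit series test, in terms of the symbol $\psi$ alone, for every Lévy process in every dimension. Its necessary and sufficient halves differ by a factor $(\log\log|\psi|)^2$, and we show that a gap of this type cannot be removed from the test. We deduce three consequences. Adding isotropic $\alpha$-stable noise forces (H) when $\alpha>2d/(d+1)$, but not when $\alpha<2d/(d+1)$. If $\operatorname{Re}\psi$ is almost radially increasing, then (H) fails exactly for processes of bounded variation with nonzero drift. Finally, a generic Lévy process fails (H).

## 1. Introduction

Let $X$ be a Lévy process in $\mathbb R^d$ with $X_0=0$, generator $L$ and symbol $\psi$:
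$$
\mathbb E e^{i\xi\cdot X_t}=e^{-t\psi(\xi)},\qquad
\psi(\xi)=-ib\cdot\xi+\xi\cdot Q\xi+\int\big(1-e^{i\xi\cdot y}+i\xi\cdot y\,1_{|y|\le1}\big)\nu(dy).
$$
Write $A=\operatorname{Re}\psi$. Let $\mathbb P_x$ be the law of $x+X$, and let $T_B$ be the infimum of the positive times at which the path is in $B$.

A point $x$ is *regular* for $B$ if $\mathbb P_x(T_B=0)=1$. A nearly Borel set is *thin* if no point is regular for it. A set is *semipolar* if it lies in a countable union of thin sets. It is *essentially polar* if it lies in a nearly Borel set $B$ with $\mathbb P_x(T_B<\infty)=0$ for almost every $x$. We study the property

> **(H)** Every semipolar set is essentially polar.

When the resolvent is absolutely continuous, "almost every" can be replaced by "every", and this is Hunt's classical hypothesis [HSW, §1]. We do not assume absolute continuity.

### The Dirichlet problem

Klimsiak, Rozkosz and Słomiński [KRS] study the problem $-Lu=f(\cdot,u)$ in $D$, $u=g$ on $D^c$, for general nonsymmetric $L$. They prove stability under convergence of symbols. Their key condition is that the exit times from $D$ and $\overline D$ agree. It forces the process to leave $D$ at a point regular for $D^c$. They verify it for $C^0$ domains when the resolvent is absolutely continuous.

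A more basic question is this: for which $L$ does the process leave *every* bounded open set at a regular point, from almost every starting point? This is the Kellogg property, and it is equivalent to (H). Indeed, the irregular points of $D^c$ form a semipolar set [BG, II.3.3]. Conversely, if (H) fails, there is a compact thin set $K$ that is not essentially polar (see §3), and one takes for $D$ a large ball with $K$ removed.

Getoor conjectured that essentially all Lévy processes satisfy (H), apart from cases resembling uniform motion. Bertoin [Be, p. 70] describes the question of which ones do as the major open problem in their potential theory.

### Previous results

The following are the main general results. Several of them assume an absolutely continuous resolvent.

- Kanda [K1] and Forst [Fo] proved (H) under the sector condition $|\operatorname{Im}\psi|\le C(1+A)$. Rao [Ra] allowed $|1+\psi|\le(1+A)f(1+A)$, with $f$ increasing and $\int^\infty d\lambda/(\lambda f(\lambda))=\infty$. Refinements are in [HSZ, HS2].
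- (H) holds if $Q$ is nondegenerate [HS1], or if $d=1$ and $A(\xi)\ge c|\xi|/\log|\xi|$ for large $|\xi|$ [HS3]. It also holds for driftless special subordinators [HSZ], and under a triangle property of the Green function [HN].
- Bounded variation with nonzero drift is an obstruction to (H), also when it occurs in a projection [Br, HS4].
- There are exact criteria in terms of capacity or energy [K2, Ra, HSZ]. They quantify over all compact sets or all measures of finite energy.
- Very recently, Sun [S1, S2] constructed driftless subordinators that fail (H), and showed that independent sums need not preserve (H).

Thus there are sufficient conditions and particular counterexamples. To my knowledge, no general condition on the symbol alone was known to force failure, beyond the drift obstruction.

### Results

For $\psi(\xi)\ne0$ put
$$
\varepsilon(\xi)=\frac{A(\xi)}{|\psi(\xi)|},\qquad
\kappa(\xi)=\sum_{k=1}^\infty\frac1{k^2}\min\Big(1,\frac{A(k\xi)}{|\psi(\xi)|}\Big).
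$$
For $j\ge2$ define
$$
S_j=\{\xi:2^j\le|\psi(\xi)|<2^{j+1}\},\qquad
\varepsilon_j=\inf_{S_j}\varepsilon,\qquad \kappa_j=\inf_{S_j}\kappa,
$$
with $\varepsilon_j=\kappa_j=1$ if $S_j$ is empty. Since $A(k\xi)\le k^2A(\xi)$,
$$
\varepsilon_j\le\kappa_j\le2\sqrt{\varepsilon_j}.\tag{1.1}
$$

**Theorem 1.** *Let $X$ be any Lévy process in $\mathbb R^d$.*

*(a) If $\sum_j\kappa_j<\infty$, then (H) fails.*

*(b) If (H) fails, then*
$$
\sum_j\frac{\kappa_j}{\log^2j}<\infty,\qquad
\sum_j\kappa_j^p<\infty\ \text{ for all }p>1,\qquad
\sum_j\varepsilon_j<\infty .
$$

For example, if $\kappa_j\asymp j^{-a}$, then (H) holds exactly when $a\le1$. By (1.1) we also obtain a test that uses only the range of $\psi$.

**Corollary 2.** *If $\sum\varepsilon_j=\infty$, then (H) holds. If $\sum\sqrt{\varepsilon_j}<\infty$, then (H) fails.*

Rao's condition gives $\varepsilon_j+2^{-j}\ge1/f(2^{j+2})$, so the first statement contains the Kanda–Forst–Rao theorem. The second shows that a weak sector condition is *necessary*. For instance, (H) fails if, for some $\eta>0$, each shell $S_j$ with $j$ large contains a single point where $|\operatorname{Im}\psi|\ge j^{2+\eta}A$.

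Both exponents in Corollary 2 are optimal, and the logarithmic gap in Theorem 1 cannot be closed.

**Theorem 3.**

*(a) There is a driftless subordinator with smooth transition densities that satisfies (H), although $\sum\varepsilon_j^p<\infty$ for all $p>1/2$ and $\sum\kappa_j/\log^\eta j<\infty$ for all $\eta>0$.*

*(b) There is a Lévy process on $\mathbb R$ that fails (H), although $\sum\varepsilon_j^p=\infty$ for all $p\in(0,1)$ and $\sum\kappa_j/\log^\eta j=\infty$ for all $\eta<1$.*

The first application identifies a critical index that depends on the dimension.

**Theorem 4.** *If $\operatorname{Leb}\{|\psi|\le\lambda\}=O(\lambda^\gamma)$ as $\lambda\to\infty$ for some $\gamma<(d+1)/2$, then (H) holds. In particular, $L_0-(-\Delta)^{\alpha/2}$ satisfies (H) for every Lévy operator $L_0$ if*
$$
\frac{2d}{d+1}<\alpha\le 2 .
$$
*For each $\alpha\in(0,2d/(d+1))$ there is a Lévy operator $L_0$ for which it fails (H).*

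The second proves Getoor's conjecture, in exact form, for a large natural class. No scaling hypothesis and no hypothesis on $\operatorname{Im}\psi$ is needed.

**Theorem 5.** *Suppose that*
$$
A(\eta)\le C(1+A(\xi))\quad\text{whenever }|\eta|\le|\xi|.\tag{1.2}
$$
*Then (H) fails if and only if $X$ has bounded variation and nonzero drift.*

*Condition (1.2) holds if $Q$ is a multiple of the identity and $\nu$ has a density $n$ with $n(y)+n(-y)$ comparable to a radial nonincreasing function.*

This covers every real Lévy process whose Lévy density is monotone on each half-line, including all real self-decomposable processes.

For the third application, give the set of symbols the topology of weak convergence of the law of $X_1$. This is a Polish space in which convergence means pointwise convergence of symbols [Sa, Lemmas 7.7 and 7.8]. It is the convergence used in [KRS].

**Theorem 6.** *The symbols that fail (H) contain a dense $G_\delta$ set. Likewise, a generic subordinator is driftless and fails (H).*

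Two questions remain open here: the optimal power of $\log j$ in Theorem 1(b), which lies between $1$ and $2$, and the endpoint $\alpha=2d/(d+1)$ for $d\ge2$.

### Ideas and credit

If $\kappa(\xi)$ is small, then $e^{i\xi\cdot X_t}$ is an accurate clock for one revolution. In §2 we synchronize clocks of all speeds, using random phases, and obtain a thin set that the process hits. Reading time from phases also appears in Sun's example [S2, §1.1]. Our construction needs no independence or arithmetic relation between the clocks.

For the converse we count visits to a thin set. The energy identity in §3 is a concrete form of ideas of Kanda and Rao. The new ingredient is the chain inequality of §4, a discrete analogue of the Modica–Mortola bound for the cost of an interface [MM]. The Lévy measures in §5.1 are of the lacunary type used in [S1].

Constants $c,C>0$ may change from line to line.

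## 2. Proof of Theorem 1(a)

**Lemma 7.** *Suppose $\psi(\xi)=A(\xi)-iv$ with $v\ge|\psi(\xi)|/2>0$. Put $W_s=\exp(i\xi\cdot X_s-ivs)$ and $s_0=66\pi/v$. Then, with an absolute constant $C$,*
$$
\mathbb E\sup_{s\le s_0}|W_s-1|\le C\kappa(\xi).
$$

*Proof.* We use the Fourier series
$$
|1-e^{i\phi}|=\frac8\pi\sum_{k\ge1}\frac{1-\cos k\phi}{4k^2-1}.
$$
Let $W'$ be an independent copy of $W$. Since $\mathbb EW_s=e^{-sA(\xi)}$, for $s\le s_0$ we have
$$
\mathbb E|W_s-1|\le\mathbb E|W_s-W_s'|+sA(\xi)
=\frac8\pi\sum_{k\ge1}\frac{1-e^{-2sA(k\xi)}}{4k^2-1}+sA(\xi)\le C\kappa(\xi).
$$
Let $a=\sup_{s\le s_0}\mathbb E|W_s-1|$. Apply the strong Markov property at the first time $|W-1|$ exceeds $u+2a$. By Markov's inequality, the remaining increment up to time $s_0$ has modulus at most $2a$ with conditional probability at least $1/2$. Hence
$$
\mathbb P\Big(\sup_{s\le s_0}|W_s-1|>u+2a\Big)\le2\,\mathbb P(|W_{s_0}-1|\ge u).
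$$
Integrating in $u$ bounds the expected supremum by $4a$. ∎

Now assume $\sum\kappa_j<\infty$.

**Step 1: the clocks.** For large $n$, choose $\xi_n\in S_{4n}$ with $\sum\kappa(\xi_n)<\infty$. After changing the sign of $\xi_n$ if necessary, $v_n=-\operatorname{Im}\psi(\xi_n)$ is positive and $v_n/|\psi(\xi_n)|\to1$. Put $t_n=2\pi/v_n$. Discard finitely many terms and renumber, so that for all $n\ge1$ Lemma 7 applies and
$$
7\le t_n/t_{n+1}\le33,\qquad\text{hence}\qquad \sum_{k>n}t_k\le t_n/6 .
$$
Let $[u]_n$ be the representative of $u$ modulo $t_n$ in $(-t_n/2,t_n/2]$. Define
$$
\theta_n(x)=\frac{\xi_n\cdot x}{v_n},\qquad e_n(s)=[\theta_n(X_s)-s]_n,\qquad E_n=\sup_{s\le33t_n}|e_n(s)|.
$$
Lemma 7 gives $\mathbb EE_n\le Ct_n\kappa(\xi_n)$. So the nonincreasing functions $G_n(u)=\mathbb P(E_n\ge u)+\mathbb P(E_{n+1}\ge u)$ satisfy
$$
\sum_n\frac1{t_{n+1}}\int_0^\infty G_n(u)\,du<\infty.\tag{2.1}
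$$

Given phases $\omega_n\in[0,t_n)$, set
$$
z_n(x)=[\theta_n(x)-\omega_n]_n,\qquad g_n=z_n-z_{n+1},\qquad m_n=\min(g_n,\,t_{n+1}-g_n).
$$
Define the Borel sets
$$
F_N=\Big\{x:\ m_n(x)>0\text{ for all }n\ge N,\quad\sum_{n\ge N}G_n\big(m_n(x)/2\big)<\infty\Big\}.
$$
On $F_N$ we have $0<g_n<t_{n+1}$ for $n\ge N$. Since $z_n\to0$, telescoping gives $0<z_n<t_n/6$ there.

**Step 2: no point of $F_N$ is regular for $F_N$.** Fix $x\in F_N$. By the Borel–Cantelli lemma, almost surely there is $N'\ge N$ such that
$$
E_n,\ E_{n+1}<m_n(x)/2\le t_{n+1}/4\qquad(n\ge N').
$$
Suppose that $y=x+X_s\in F_N$ for some $0<s\le t_{N'}/2$. Put $\Delta_n=z_n(y)-z_n(x)$. For $n\ge N$,
$$
|\Delta_n|<t_n/6,\qquad \Delta_n-s-e_n(s)\in t_n\mathbb Z .
$$
We show by induction that $s\le t_n/2$ for all $n\ge N'$, which is impossible.

If $s\le t_n/2$, then $|\Delta_n-s-e_n(s)|<t_n$, so $\Delta_n=s+e_n(s)$. Also
$$
|\Delta_{n+1}-\Delta_n|=|g_n(y)-g_n(x)|<t_{n+1}-m_n(x).
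$$
Therefore
$$
|\Delta_{n+1}-s-e_{n+1}(s)|<t_{n+1}-m_n(x)+E_n+E_{n+1}<t_{n+1}.
$$
The left side is a multiple of $t_{n+1}$, so it is zero. Thus $s\le t_{n+1}/6+t_{n+1}/4\le t_{n+1}/2$, which completes the induction.

It follows that every compact subset of $F_N$ is thin, because points outside a closed set are not regular for it.

**Step 3: for suitable phases, some $F_N$ is hit.** Take the $\omega_n$ independent and uniform, and independent of $X$. Fix $x\in\mathbb R^d$. Put $\tau_0=1$, and define $U_n\in[0,t_n)$ and $\tau_n$ recursively by
$$
U_n\equiv\omega_n-\theta_n(x+X_{\tau_{n-1}})\pmod{t_n},\qquad \tau_n=\tau_{n-1}+U_n .
$$
Given $X,\omega_1,\dots,\omega_{n-1}$, the variable $U_n$ is uniform. Hence the $U_n$ are independent and uniform, and *the sequence $U=(U_n)$ is independent of $X$*.

Let $\tau=\lim\tau_n$ and $y=x+X_\tau$. Put
$$
e_n'=[\theta_n(X_\tau-X_{\tau_{n-1}})-(\tau-\tau_{n-1})]_n .
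$$
Given $U$, these times are deterministic, and $\tau-\tau_{n-1}\le2t_n$. So $\mathbb P(|e_n'|\ge u\mid U)\le\mathbb P(E_n\ge u)$.

The variable $u_n=\min(U_{n+1},t_{n+1}-U_{n+1})$ is uniform on $[0,t_{n+1}/2]$. By (2.1), $\sum G_n(u_n/4)<\infty$ almost surely. Applying the Borel–Cantelli lemma conditionally on $U$, we get $|e_n'|,|e_{n+1}'|<u_n/4$ for all large $n$.

By the definition of $U_n$,
$$
\theta_n(y)-\omega_n\equiv\tau-\tau_n+e_n'\pmod{t_n}.
$$
For large $n$ the right side has modulus less than $t_n/2$, so it equals $z_n(y)$. Consequently $g_n(y)=U_{n+1}+e_n'-e_{n+1}'$, and $m_n(y)>u_n/2$. This shows that $y\in\bigcup_NF_N$ almost surely.

Finally, let $x$ be an independent standard Gaussian vector. By Fubini's theorem there are deterministic phases and an $N$ with $\mathbb P(x+X_\tau\in F_N)>0$. By inner regularity, the same holds with $F_N$ replaced by a compact subset $K$. Then $K$ is thin and not essentially polar. ∎

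## 3. Counting visits to a thin set

In §§3–4 we assume that (H) fails. We use two standard facts. First, $x\mapsto\mathbb E_xe^{-T_B}$ is nearly Borel [BG, §II.2]. Second, under a given initial law, the hitting time of a nearly Borel set is the decreasing limit of hitting times of compact subsets [BG, §I.10].

Some thin set $B$ is not essentially polar. It is the union of the sets $B\cap\{x:\mathbb E_xe^{-T_B}\le1-1/k\}$. Hence there is a compact thin set $K$, not essentially polar, with
$$
a:=\sup_{y\in K}\mathbb E_ye^{-T_K}<1 .
$$
Let $T^1=T_K$ and let $T^{k+1}$ be the first hitting time of $K$ after $T^k$. These times are positive and strictly increasing while finite. By the strong Markov property,
$$
\mathbb E_xe^{-T^k}\le a^{k-1}\mathbb E_xe^{-T_K}.\tag{3.1}
$$
So $T^k\to\infty$, and the $T^k$ list all visits to $K$ at positive times. The process spends zero time in $K$, and integrating over the starting point gives $\operatorname{Leb}(K)=0$.

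Let $K'$ be the closed $1$-neighbourhood of $K$. Then $\mathbb E_x\int_0^\infty e^{-s}1_{K'}(X_s)\,ds\ge c\,\mathbb E_xe^{-T_K}$, so
$$
\int\mathbb E_xe^{-T_K}\,dx<\infty.\tag{3.2}
$$

For Borel $g$ with $0\le g(s)\le Ce^{-s}$, define the random function
$$
\mathcal N_g(x)=\sum_{s>0}g(s)1_K(x+X_s).
$$
We use the convention $\hat f(\xi)=\int e^{i\xi\cdot x}f(x)\,dx$.

**Lemma 8.** *There are a finite nonzero measure $\mu$ on $K$ and a measure $\Gamma$ on $(0,\infty)$, with $\int e^{-r}\Gamma(dr)<\infty$, such that*
$$
\widehat{\mathcal N_g}(\xi)=\hat\mu(\xi)\int_0^\infty g(s)e^{-i\xi\cdot X_s}\,ds\quad\text{a.s.},\tag{3.3}
$$
$$
\mathbb E\int\mathcal N_g^2\,dx=\mu(K)\int g^2\,ds+2\iint g(s)g(s+r)\,ds\,\Gamma(dr).\tag{3.4}
$$

*Proof.* For bounded Borel $f\ge0$, consider
$$
I_t^f=\int\sum_{0<s\le t}(f1_K)(x+X_s)\,dx .
$$
It has finite mean by (3.1) and (3.2). By translation invariance of Lebesgue measure, it has stationary independent increments. It is nondecreasing and right-continuous, and its jump at time $t$ is $\int(f1_K)(x+X_t)\,dx=0$.

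A continuous nondecreasing Lévy process is deterministic. So $I_t^f=t\mu(f)$, where $\mu(f)=\mathbb EI_1^f$. The measure $\mu$ is nonzero because $K$ is not essentially polar.

Using a countable determining class, we conclude that almost surely, for all Borel $F\ge0$ simultaneously,
$$
\int\sum_{s>0}F(s,x+X_s)1_K(x+X_s)\,dx=\int_0^\infty\!\!\int F(s,y)\,\mu(dy)\,ds.\tag{3.5}
$$
This extends to integrable $F$. Applying it pathwise to $F(s,y)=g(s)e^{i\xi\cdot(y-X_s)}$ gives (3.3).

Put $\Gamma(dr)=\int\mu(dy)\sum_k\mathbb P_y(T^k\in dr)$. Then $\int e^{-r}\Gamma(dr)<\infty$ by (3.1). To obtain (3.4), expand $\mathcal N_g^2$ as a sum over pairs of visits, apply the strong Markov property at the earlier visit, and use (3.5). ∎

Define
$$
\sigma(d\xi)=(2\pi)^{-d}|\hat\mu(\xi)|^2d\xi,\qquad
\Phi_t(z)=2\operatorname{Re}\int_0^t(1-r/t)e^{-rz}\,dr .
$$
Note that $\mathbb E\big|\int_u^{u+t}e^{-i\xi\cdot X_s}ds\big|^2=t\,\Phi_t(\psi(\xi))$. Apply Plancherel's theorem and Lemma 8, first with $g(s)=e^{-\lambda s}$ for $\lambda\ge1$, and then with $g=1_{(0,t]}$. This gives
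$$
\mathcal E(\lambda):=\int\operatorname{Re}\frac1{\lambda+\psi}\,d\sigma=\frac{\mu(K)}2+\int e^{-\lambda r}\,\Gamma(dr),
$$
$$
V(t):=\int\Phi_t(\psi)\,d\sigma=\mu(K)+2\int(1-r/t)^+\,\Gamma(dr).
$$
Thus $\mathcal E$ is finite and decreases to $\mu(K)/2$, while $V$ is finite and nondecreasing. Put
$$
M(\lambda)=\int\frac{A}{\lambda^2+|\psi|^2}\,d\sigma .
$$
Then $M(1)\le2\mathcal E(1)$, and $M(\lambda)\downarrow0$ as $\lambda\to\infty$ by dominated convergence.

**Lemma 9.** *As $j\to\infty$, $\sigma(S_j)\sim\pi^{-1}\mu(K)\,2^j$. Moreover $\sum\varepsilon_j<\infty$.*

*Proof.* A direct calculation gives
$$
\Big|\operatorname{Re}\frac1{\lambda+\psi}-\frac{\lambda}{\lambda^2+|\psi|^2}\Big|\le\frac{A}{\lambda^2+|\psi|^2}.
$$
Hence $\int(s+|\psi|^2)^{-1}d\sigma\sim\frac12\mu(K)s^{-1/2}$ as $s\to\infty$.

Karamata's theorem for Stieltjes transforms [BGT, Theorem 1.7.4] says that, for a measure $m$ on $[0,\infty)$, the relation $\int(s+u)^{-1}m(du)\sim cs^{-1/2}$ implies $m[0,u]\sim(2c/\pi)u^{1/2}$. Therefore $\sigma\{|\psi|\le r\}\sim\mu(K)r/\pi$, which proves the first claim. The second follows from
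$$
M(1)\ge\tfrac15\sum_j\varepsilon_j2^{-j}\sigma(S_j).\qquad∎
$$

## 4. The chain inequality and the proof of Theorem 1(b)

The triangle inequality bounds the squared displacement along a chain of $k$ steps by $k$ times the sum of the squared steps. The next lemma removes the factor $k$ for nonnegative vectors that are nearly concentrated on one coordinate and have nearly constant mass.

**Lemma 10.** *Let $a^0,\dots,a^k\in[0,\infty)^J$. Let $s_l$ be the sum of the coordinates of $a^l$, and let $p_l=s_l^2-|a^l|^2$. Then $|a^k-a^0|^2\le81H$, where*
$$
H=\sum_{l=0}^k\big(p_l+(s_l-s_0)^2\big)+\sum_{l=0}^{k-1}|a^{l+1}-a^l|^2 .
$$

*Proof.* Let $a_*^l$ be a largest coordinate of $a^l$, and let $\mathbf e(l)$ be the corresponding basis vector. Since $|a^l|^2\le a_*^ls_l$, we have $p_l\ge(s_l-a_*^l)^2$. Hence $|a^l-s_l\mathbf e(l)|^2\le2p_l$, and
$$
|a^l-s_0\mathbf e(l)|\le\sqrt{2p_l}+|s_l-s_0|\le2\sqrt H .
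$$
If all the $\mathbf e(l)$ agree, then $|a^k-a^0|\le4\sqrt H$. Otherwise two consecutive ones differ, which gives $\sqrt2\,s_0\le5\sqrt H$. Then $|a^k-a^0|\le4\sqrt H+\sqrt2\,s_0\le9\sqrt H$. ∎

The sequence $Z(i)=V(2^{-i})+M(2^i)$, $i\ge0$, is finite, nonnegative and nonincreasing. For integers $N\ge1$ and $j\ge2N$, put
$$
\Theta(j,N)=2^{-N}+Z(j-2N)-Z(j+N).
$$

**Proposition 11.** *Let $j\ge2N\ge2$ and $t=2^{-j}$. Let $Y$ be a random vector such that*
$$
\mathbb E|1-e^{i\xi\cdot Y}|^2\le4tA(\xi)\qquad\text{for all }\xi.\tag{4.1}
$$
*Then for all integers $1\le k\le2^N$,*
$$
2^{-j}\int_{S_j}\mathbb E|1-e^{ik\xi\cdot Y}|^2\,\sigma(d\xi)\le Ck\,\Theta(j,N),
$$
*where $C$ does not depend on $j,N,k$ or $Y$.*

*Proof.* We first record three properties of $\Phi$. For $\operatorname{Re}z\ge0$,
$$
0\le\Phi_s(z)\le\min\Big(s,\ 5\operatorname{Re}\frac1{1/s+z}\Big),\qquad
\Big|\Phi_s(z)-2\operatorname{Re}\frac1z\Big|\le\frac4{s|z|^2},\tag{4.2}
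$$
$$
\Phi_s(z)\ge cs\qquad\text{if }1\le s|z|\le2.\tag{4.3}
$$
By scaling we may take $s=1$. The function $\Phi_1$ is bounded and harmonic in the half-plane, with boundary values $\Phi_1(iu)=2(1-\cos u)/u^2$. The maximum principle gives the first part of (4.2), and also strict positivity in the open half-plane. Compactness then gives (4.3). The second part of (4.2) follows from $\Phi_1(z)=2\operatorname{Re}\big(z^{-1}-(1-e^{-z})z^{-2}\big)$.

Put
$$
J=4^N,\qquad \lambda=\frac1{Jt}=2^{j-2N},\qquad \Lambda=2^{j+N}.
$$
Let $\rho$ be the law of $X$ at an independent exponential time of rate $\Lambda$, so that $\hat\rho=\Lambda/(\Lambda+\psi)$. Write $d\sigma'=|\hat\rho|^2d\sigma$. Define a random function $R$ with values in $[0,\infty)^J$ by
$$
R_h=\mathcal N_{1_{(ht,(h+1)t]}}*\rho,\qquad h=0,\dots,J-1 .
$$
Take $Y$ independent of $X$, and apply Lemma 10 to $a^l=R(x+lY)$.

Write $\langle F\rangle=(Jt)^{-1}\mathbb E\int F\,dx$ and $\chi_l(\xi)=\mathbb E|1-e^{il\xi\cdot Y}|^2$. By (3.3) and Plancherel's theorem,
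$$
\begin{aligned}
\langle|a^k-a^0|^2\rangle&=\int\Phi_t(\psi)\chi_k\,d\sigma', &
\langle|a^{l+1}-a^l|^2\rangle&=\int\Phi_t(\psi)\chi_1\,d\sigma',\\
\langle(s_l-s_0)^2\rangle&=\int\Phi_{Jt}(\psi)\chi_l\,d\sigma', &
\langle p_l\rangle&=\int(\Phi_{Jt}-\Phi_t)(\psi)\,d\sigma' .
\end{aligned}
$$
On $S_j$ we have $|\hat\rho|\ge1/2$. So by (4.3), the first quantity is at least $ct\int_{S_j}\chi_k\,d\sigma$. It remains to bound each of the other three by $C\Theta(j,N)$.

*The second and third quantities.* By (4.1), $\chi_1\le4\min(1,tA)$. Since $\chi_l\le l^2\chi_1$, also $\chi_l\le4\min(1,JtA)$ for $l\le k$. For $s\in\{t,Jt\}$, (4.2) gives
$$
\Phi_s(\psi)\min(1,sA)\le\frac{10A}{\lambda^2+|\psi|^2}.
$$
Both quantities are therefore at most
$$
40\int\frac{A}{\lambda^2+|\psi|^2}\cdot\frac{\Lambda^2}{\Lambda^2+|\psi|^2}\,d\sigma
=\frac{40\Lambda^2}{\Lambda^2-\lambda^2}\big(M(\lambda)-M(\Lambda)\big)\le C\Theta(j,N).
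$$

*The fourth quantity.* Since $Jt\le1$, (4.2) gives
$$
|(\Phi_{Jt}-\Phi_t)(\psi)|\le\frac{9}{t(1+|\psi|^2)}.
$$
Also $1-|\hat\rho|^2\le2A/\Lambda+|\psi|^2/|\Lambda+\psi|^2$. Hence
$$
\langle p_l\rangle\le V(Jt)-V(t)+\frac9{t\Lambda}\big(2M(1)+\mathcal E(\Lambda)\big)\le C\Theta(j,N),
$$
because $t\Lambda=2^N$. ∎

**Proof of Theorem 1(b).** Lemma 9 gives $\sum\varepsilon_j<\infty$.

Let $Y$ be the difference of two independent copies of $X_t$, where $t=2^{-j}$. Then $\chi_k(\xi)=2(1-e^{-2tA(k\xi)})$. So (4.1) holds, and on $S_j$ we have $\chi_k(\xi)\ge\min(1,A(k\xi)/|\psi(\xi)|)$.

By Lemma 9 and Proposition 11, there are $j_0$ and $C_0$ such that, for $j\ge\max(j_0,2N)$,
$$
\kappa_j\le\frac1{\sigma(S_j)}\int_{S_j}\kappa\,d\sigma
\le C\sum_{k\le2^N}\frac{\Theta(j,N)}k+2^{-N}\le C_0N\,\Theta(j,N).\tag{4.4}
$$

Put $\beta_i=Z(i)-Z(i+1)$, a nonnegative summable sequence. For $2^m\le j<2^{m+1}$ with $m$ large, take $N=2m$. Each $\beta_i$ occurs in at most $6m$ of the resulting quantities $\Theta(j,N)$, and only if $2^{m-1}\le i<2^{m+2}$. Therefore
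$$
\sum_{2^m\le j<2^{m+1}}\frac{\kappa_j}{\log^2j}\le C2^{-m}+C\sum_{2^{m-1}\le i<2^{m+2}}\beta_i .
$$
This is summable in $m$.

Finally, for fixed $N$,
$$
\sum_{j\ge2N}\big(Z(j-2N)-Z(j+N)\big)\le3NZ(0).
$$
So (4.4) shows that $\kappa_j>2C_0N2^{-N}$ for at most $CN2^N$ values of $j$. This implies $\sum\kappa_j^p<\infty$ for every $p>1$. ∎

## 5. Proof of Theorem 3

### 5.1 A family for which Theorem 1(a) is exact

Let $q_n\ge32$ be integers with $q_n=O(n^2)$. Define
$$
t_n=2^{-n^2},\qquad w_1=1,\quad w_{n+1}=\frac{w_n}{q_n^2},\qquad
x_n=t_nw_{n+1},\qquad r_n=\frac{q_n^2-1}{t_n}.
$$
Then $r_nx_n=w_n-w_{n+1}$, and $x_{n-1}/x_n$ is an integer. Let $X$ be the driftless subordinator with symbol
$$
\psi(\xi)=\sum_nr_n(1-e^{i\xi x_n}).
$$
If $\pi/x_{n-1}\le|\xi|\le\pi/x_n$, then $A(\xi)\ge2r_n(x_n/x_{n-1})^2$. Both this lower bound and $|\xi|$ equal $2^{n^2+o(n^2)}$. So $A(\xi)\ge|\xi|^{1-o(1)}$, and the transition densities are smooth.

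**Proposition 12.** *For this subordinator the following are equivalent: (i) $\sum1/q_n<\infty$; (ii) $\sum\sqrt{\varepsilon_j}<\infty$; (iii) $\sum\kappa_j<\infty$; (iv) (H) fails.*

*Proof.* (i)⇒(ii). If $\xi\in(2\pi/x_{n-1})\mathbb Z$, the terms of $\psi(\xi)$ with index less than $n$ vanish. Taylor's formula gives
$$
|\psi(\xi)+i\xi w_n|\le\tfrac12\xi^2x_nw_n=\tfrac12(\xi w_n)^2t_nq_n^{-2}.
$$
Here $\xi w_n$ runs through $(2\pi/t_{n-1})\mathbb Z$. If $(n-1)^2+4\le j<n^2+4$, we can choose $\xi w_n\in[\frac542^j,\frac742^j]$. The error is then at most $2^{2j+1-n^2}q_n^{-2}<2^j/4$. Hence $\xi\in S_j$, and
$$
\varepsilon_j\le2^{j+1-n^2}q_n^{-2}\qquad\big((n-1)^2+4\le j<n^2+4\big).\tag{5.1}
$$
Summing square roots proves (ii).

(ii)⇒(iii)⇒(iv) follow from (1.1) and Theorem 1(a).

(iv)⇒(i). For large $n$, apply Proposition 11 with
$$
j=n^2,\qquad t=t_n,\qquad N=\lfloor n/4\rfloor,\qquad k=q_n,\qquad Y=q_nx_n .
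$$
Condition (4.1) holds because $|1-e^{i\xi Y}|^2\le2q_n^2(1-\cos\xi x_n)\le4tA(\xi)$.

Let $\phi_m\in(-\pi,\pi]$ be congruent to $\xi x_m$ modulo $2\pi$, and put $\vartheta=\sum_{m\ge n}tr_m\phi_m$. The numbers $tr_m$, $m\ge n$, are integers, and $kY=tw_n=\sum_{m\ge n}tr_mx_m$. Hence $e^{ik\xi Y}=e^{i\vartheta}$.

For $|\phi|\le\pi$ we have $|1-e^{i\phi}+i\phi|\le3(1-\cos\phi)$. So, uniformly in $\xi$,
$$
|t\psi(\xi)+i\vartheta|\le3tA(\xi)+2t\sum_{m<n}r_m=3tA(\xi)+o(1).
$$
If $n$ is large, $\xi\in S_j$ and $tA(\xi)\le1/10$, it follows that $1/2\le|\vartheta|\le5/2$. Thus $|1-e^{ik\xi Y}|\ge c$ for such $\xi$.

These $\xi$ carry at least half of $\sigma(S_j)$, by Lemma 9 and the bound
$$
\int_{S_j}tA\,d\sigma\le5\cdot2^jM(2^j)=o(2^j).
$$
Proposition 11 now gives $1/q_n\le C\Theta(n^2,\lfloor n/4\rfloor)$. The intervals $[n^2-n/2,\,n^2+n/4]$ are disjoint, so the right side is summable. ∎

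For Theorem 3(a), take $q_n=\lceil32n\log(n+2)\rceil$. Then (H) holds by Proposition 12. The stated series converge by (5.1) and (1.1).

### 5.2 The opposite example

We use a theorem of Kesten and Bretagnolle [Br, Theorem 8]. For a real Lévy process of bounded variation with nonzero drift, $0$ is not regular for $\{0\}$, and every point of some half-line is hit with positive probability. By projecting on the drift direction, we obtain:

> **(KB)** A Lévy process in $\mathbb R^d$ of bounded variation with nonzero drift fails (H).

For $n\ge20$ put $R_n=2^{n^2}$ and $a_n=1/(n\log n\,(\log\log n)^2)$. Let
$$
\psi(\xi)=-i\xi+\sum_na_nR_n\frac{\xi^2}{R_n^2+\xi^2}.
$$
The Lévy density is $\frac12\sum a_nR_n^2e^{-R_n|y|}$, whose first absolute moment is $\sum a_n<\infty$. So (H) fails by (KB). Also $|\psi(\xi)|\asymp|\xi|$.

The $n$th term alone gives $\varepsilon_{n^2}\ge ca_n$. Hence $\sum\varepsilon_j^p=\infty$ for $p<1$.

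Now let $a_nR_n\le2^j\le R_n$ and $\xi\in S_j$. For $k\ge R_n/|\xi|$ we have $A(k\xi)\ge a_nR_n/2$. Therefore
$$
\kappa(\xi)\ge\frac{a_nR_n}{2^{j+2}}\sum_{k\ge R_n/|\xi|}k^{-2}\ge ca_n .
$$
There are at least $c\log n$ such values of $j$, and these ranges are disjoint for large $n$. For $\eta<1$ it follows that
$$
\sum_j\frac{\kappa_j}{\log^\eta j}\ge c\sum_na_n(\log n)^{1-\eta}=\infty .
$$
This proves Theorem 3(b). ∎

## 6. Applications

### Proof of Theorem 4

The Lévy–Khintchine formula gives
$$
\psi(\xi)+\psi(\eta)-\psi(\xi+\eta)=-2\xi\cdot Q\eta+\int(1-e^{i\xi\cdot y})(1-e^{i\eta\cdot y})\,\nu(dy).
$$
By the Cauchy–Schwarz inequality,
$$
|\psi(\xi+\eta)-\psi(\xi)-\psi(\eta)|\le2\sqrt{A(\xi)A(\eta)}.\tag{6.1}
$$
Consequently $\sqrt A$ and $\sqrt{|\psi|}$ are subadditive, and by induction
$$
|\psi(k\xi)-k\psi(\xi)|\le k^2A(\xi).\tag{6.2}
$$

**The positive statement.** Put $\Omega_\lambda=\{|\psi|\le\lambda\}$. Suppose that the volume bound holds and (H) fails. Then $\varepsilon_j\to0$ by Theorem 1(b).

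Fix $k$, a power of $2$. For every large $\lambda=2^j$ there is $\zeta\in S_{j+3}$ with $A(\zeta)\le\lambda/k^2$. By (6.2), for $1\le l\le k$,
$$
7\lambda\le|\psi(l\zeta)|\le(16k+1)\lambda,\qquad A(l\zeta)\le\lambda .
$$
Since $\Omega_\lambda-\Omega_\lambda\subset\Omega_{4\lambda}$, the $k$ sets $\Omega_\lambda+l\zeta$ are disjoint.

For $\eta$ in their union, (6.1) gives $A(\eta)\le4\lambda$ and $|\psi(\eta)|\le20k\lambda$. Then (6.2) gives $|\psi(k\eta)|\le32k^2\lambda$. Dilating the union by $k$, we obtain
$$
\operatorname{Leb}(\Omega_{32k^2\lambda})\ge k^{d+1}\operatorname{Leb}(\Omega_\lambda).
$$
Since $\operatorname{Leb}(\Omega_\lambda)>0$, iteration gives $(32k^2)^\gamma\ge k^{d+1}$. Letting $k\to\infty$ gives $\gamma\ge(d+1)/2$, a contradiction.

The symbol of $L_0-(-\Delta)^{\alpha/2}$ has real part at least $|\xi|^\alpha$, so it satisfies the volume bound with $\gamma=d/\alpha$.

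**Sharpness.** For $d=1$, take $\psi(\xi)=|\xi|^\alpha-i\xi$ and use (KB).

For $d\ge2$, choose $\beta$ with $\max(1,\alpha)<\beta<2d/(d+1)$. Then choose $\delta>0$ with $2\beta+3\delta\le2d(2-\beta)$. Put $x_n=2^{-n^2}$ and $r_n=x_n^{-\beta}$, and let $\mathbf e_n$ run cyclically through the $d$ coordinate vectors. Since $\sum r_nx_n^2<\infty$, the function
$$
\psi(\xi)=|\xi|^\alpha+\sum_mr_m\big(1-e^{ix_m\xi\cdot\mathbf e_m}+ix_m\xi\cdot\mathbf e_m\big)
$$
is a symbol of the required form.

Evaluate it at $\xi=u\mathbf e_n/x_n$, where $2^{\delta n}\le u\le2^{(2\beta+2\delta)n}$ and $n$ is large. Only indices $m\equiv n\pmod d$ contribute, and we have the following estimates.

- The term $m=n$ equals $ir_nu+O(r_n)$, and $|\xi|^\alpha\le r_n$.
- The terms $m<n$ contribute at most $2r_nu\sum_{m<n}(x_n/x_m)^{\beta-1}\le Cr_nu\,2^{-(\beta-1)n}$.
- The terms $m\ge n+d$ contribute at most $r_nu^2\sum_{m\ge n+d}(x_m/x_n)^{2-\beta}\le Cr_nu\,2^{-\delta n}$.

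Thus $\psi(\xi)=ir_nu\,(1+O(2^{-cn}))$.

Since $r_{n+1}/r_n=2^{\beta(2n+1)}$, the intervals covered by $r_nu$ overlap for consecutive large $n$. So for each large $j$ we can arrange $r_nu=\frac322^j$, with $n\asymp\sqrt j$. This gives $\varepsilon_j\le C2^{-c\sqrt j}$, and (H) fails by Corollary 2. ∎

### Proof of Theorem 5

One direction is (KB). For the other, assume (1.2) and suppose that (H) fails. Then $\sum\varepsilon_j<\infty$, and in particular $\psi$ is unbounded. Define
$$
h(r)=r^2\operatorname{tr}Q+\int\min(1,r^2|y|^2)\,\nu(dy),\qquad
b(r)=b+\int y\,(1_{|y|\le1/r}-1_{|y|\le1})\,\nu(dy).
$$
The average of $1-\cos(\eta\cdot y)$ over $|\eta|\le r$ is comparable to $\min(1,r^2|y|^2)$. This fact and the Lévy–Khintchine formula give
$$
h(r)\le C\sup_{|\eta|\le r}A(\eta),\qquad
|\psi(\xi)+i\xi\cdot b(r)|\le2h(r)\quad(|\xi|\le r).\tag{6.3}
$$

Let $r_j=\min\{|\xi|:|\psi(\xi)|\ge2^j\}$. Then $r_j\uparrow\infty$ and $\max_{|\xi|\le r_j}|\psi(\xi)|=2^j$. Every $\xi\in S_j$ has $|\xi|\ge r_j$, so (1.2) and (6.3) give $h(r_j)\le C(1+2^{j+1}\varepsilon_j)$. Hence $\gamma_j=2^{-j}h(r_j)$ is summable.

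Maximizing over $|\xi|\le r_j$ in the second part of (6.3) gives
$$
r_j|b(r_j)|=2^j(1+O(\gamma_j)).\tag{6.4}
$$
Therefore, for large $j$,
$$
|b(r_{j+1})-b(r_j)|\le\int_{1/r_{j+1}<|y|\le1/r_j}|y|\,\nu(dy)
\le\frac{h(r_{j+1})}{r_j}\le4\gamma_{j+1}|b(r_j)| .
$$
The relative changes of $b(r_j)$ are summable, so $b(r_j)$ converges to a vector $b_0\ne0$. Summing the same inequalities gives $\int_{|y|\le1}|y|\,\nu(dy)<\infty$.

By (6.4), $r_j\asymp2^j$. So $h(r_j)=o(r_j)$, which forces $Q=0$. Thus $X$ has bounded variation, and its drift is $b_0\ne0$.

For the last assertion of the theorem, note that $A$ depends on $n$ only through $n(y)+n(-y)$. A radial nonincreasing function is a mixture of indicators of centred balls. By the comparison used for (6.3), $A$ is then comparable to a nondecreasing function of $|\xi|$. This gives (1.2). ∎

### Proof of Theorem 6

Let $O_j$ be the set of symbols for which some $\xi$ satisfies
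$$
2^j<|\psi(\xi)|<2^{j+1},\qquad A(\xi)<1 .
$$
This set is open, because evaluation at $\xi$ is continuous.

Compound Poisson laws are dense among infinitely divisible laws [Sa, Corollary 8.8]. By rounding the jumps, so are those with jumps in some lattice $n^{-1}\mathbb Z^d$. Add a drift $\delta\mathbf e_1$ to such a process. The new symbol satisfies
$$
\psi(2\pi nl\,\mathbf e_1)=-2\pi i\,nl\delta\qquad(l\in\mathbb Z),
$$
so it lies in $O_j$ for all small $\delta>0$. Hence $O_j$ is dense.

By Baire's theorem, $\bigcap_jO_j$ is a dense $G_\delta$ set. On it $\varepsilon_j\le2^{-j}$ for all $j$, so (H) fails by Corollary 2.

The same argument works in the closed subspace of subordinators. There the drift equals $\inf_{u>0}\big(-u^{-1}\log\mathbb Ee^{-uX_1}\big)$, which is upper semicontinuous. So the driftless subordinators form a $G_\delta$ set, and it is dense because it contains the compound Poisson subordinators. ∎
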